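\documentclass[12pt]{article}
\usepackage{amsthm,amsfonts,amsmath}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lm}[thm]{LEMMA}
\newtheorem{cl}[thm]{COROLLARY}
\theoremstyle{definition}
\newtheorem{defi}[thm]{DEFINITION}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal M}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{{\sc Monotonicity in place of dilation: Weis's Theorem on noncommutative $L_p$ spaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A theorem of Weis says that a bounded analytic semigroup of positive contractions on a Lebesgue space $L_p$, $1<p<\infty$, has maximal regularity. We prove this on the $L_p$ space of an arbitrary semifinite von Neumann algebra, and show that the generator has a bounded $H^\infty$ calculus of angle smaller than $\pi/2$. The maps need only be positive, and need only be contractions for one value of $p$. We deduce the noncommutative version of the maximal theorem of Le Merdy and Xu for the powers of a positive analytic contraction. No dilation is used. A duality argument attaches two weights to a positive contraction, and the monotonicity of sandwiched norms then places it in an analytic family of contractions that passes through Hilbert space. The Schwarz Lemma carries the analyticity of the semigroup along this family, and interpolation finishes the proof.
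\end{abstract}

\centerline{Key Words: monotonicity, duality, positive maps, maximal regularity, $H^\infty$ calculus}

\centerline{MSC: 46L52, 47A60, 47D06, 47A35}

\section{Introduction}

The deepest estimates for positive contractions on Lebesgue spaces rest on dilations and on the pointwise comparison of functions. Both tools are lost when functions are replaced by matrices. We show that, for analytic semigroups, a monotonicity inequality can do their work.

Throughout, $\M$ is a von Neumann algebra with a normal semifinite faithful trace $\tau$. We write $L_p=L_p(\M,\tau)$, with positive cone $L_p^+$, and $q=p/(p-1)$. A map $T$ on $L_p$ is {\em positive} if it preserves $L_p^+$. Its adjoint $T^\dagger$ on $L_q$ is defined by $\tau(T(x)y)=\tau(xT^\dagger(y))$, and is then positive too. Semigroups are strongly continuous.

A contraction semigroup $e^{-tA}$ is {\em bounded analytic} exactly when, for some $K\ge1$,
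\begin{equation}\label{an}
\|\lambda(\lambda+A)^{-1}\|\le K\qquad\text{for }\re\lambda>0\ .
\end{equation}
Let $\Sigma_\theta=\{\lambda\neq0:|\arg\lambda|<\theta\}$, and let $\|f\|_\theta$ be the supremum of $|f|$ on $\Sigma_\theta$. The bounded analytic functions on $\Sigma_\theta$ form $H^\infty(\Sigma_\theta)$, and those with polynomial decay at $0$ and $\infty$ form $H_0^\infty(\Sigma_\theta)$. If $A$ is sectorial of angle less than $\theta$, the Cauchy integral defines $f(A)$ for $f\in H_0^\infty(\Sigma_\theta)$; see \cite{Haase}. We say that $A$ has a {\em bounded $H^\infty$ calculus on $\Sigma_\theta$} if $\|f(A)\|\le C\|f\|_\theta$ for all such $f$.

The operator $A$ has {\em maximal regularity} if, for $1<\ell<\infty$, the mild solution of $u'+Au=G$, $u(0)=0$, satisfies $\|Au\|\le C\|G\|$ in the norm of $L_\ell(0,\infty;L_p)$. In discrete time, a contraction $T$ is {\em analytic}, or {\em Ritt}, if $\sup_n n\|T^n-T^{n+1}\|<\infty$.

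For commutative $\M$ and $1<p<\infty$ the following two theorems hold. The first extends a result of Lamberton \cite{Lam}, and the second extends Stein's maximal theorem.

\begin{thm}[Weis \cite{Weis}, Kalton and Weis \cite{KW}]\label{W}
Let $\M$ be commutative, and let $e^{-tA}$ be a bounded analytic semigroup of positive contractions on $L_p$. Then $A$ has maximal regularity, and a bounded $H^\infty$ calculus on $\Sigma_\theta$ for some $\theta<\pi/2$.
\end{thm}

\begin{thm}[Le Merdy and Xu \cite{LX}]\label{LMX}
Let $\M$ be commutative, and let $T$ be a positive analytic contraction on $L_p$. Then $\|\sup_n|T^nx|\|_p\le C\|x\|_p$.
\end{thm}

The point of Theorem~\ref{W} is the strict inequality $\theta<\pi/2$. The functions $e^{-t\lambda}$ are unbounded on any sector wider than the half plane, and a calculus on such a sector does not give maximal regularity.

The classical proofs use the dilation theorem of Akcoglu and Sucheston \cite{AS}, and interpolation among the lattices $L_p(\ell_r)$. In the noncommutative setting the relevant square functions are row and column norms, which do not belong to that scale. Moreover, Junge and Le Merdy \cite{JL} found completely positive contractions with no dilation. The noncommutative results have therefore required more hypotheses.

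Junge, Le Merdy and Xu \cite{JLX} treated positive semigroups that are self-adjoint on $L_2$ and contractive on every $L_r$, and obtained the $H^\infty$ calculus when a dilation exists. Hong, Ray and Wang \cite{HRW} constructed dilations on the closed convex hull of the Lamperti contractions. Maximal inequalities for powers were proved, in increasing generality, by Junge and Xu \cite{JX}, Bekjan \cite{Bek}, Le Merdy and Xu \cite{LX}, and Palai and Ray \cite{PR}, for maps that contract both $L_1$ and $L_\infty$. For a general positive contraction on a single $L_p$, the maximal inequality for the Ces\`aro means was obtained very recently \cite{NCA}. As far as we know, the analogues of Theorems~\ref{W} and~\ref{LMX} have remained open, even for completely positive maps on the Schatten classes.

Our approach comes from Carlen and Zhang \cite{CZ}. They study trace inequalities for classes of positive maps to which the Stinespring dilation does not apply. They write the quantity of interest as an extremum by duality, apply a monotonicity theorem to the dual variables, and prove the monotonicity theorems themselves by interpolation. One of their inputs is the monotonicity of the sandwiched R\'enyi divergences under all positive maps \cite{Beigi,MHR}. We use this scheme to avoid the dilation of Akcoglu and Sucheston. Our main result is:

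\begin{thm}\label{main}
Let $1<p<\infty$ and $K\ge1$. There are $\theta<\pi/2$ and $C<\infty$, depending only on $p$ and $K$, with the following property. For every $\M$ and every semigroup $e^{-tA}$ of positive contractions on $L_p(\M,\tau)$ satisfying \eqref{an}, the operator $A$ is sectorial of angle less than $\theta$, and
\begin{equation}\label{maineq}
\|f(A)\|\le C\|f\|_\theta\qquad\text{for all }f\in H_0^\infty(\Sigma_\theta)\ .
\end{equation}
\end{thm}

\begin{cl}[Noncommutative Weis Theorem]\label{MR}
For a semigroup $e^{-tA}$ of positive contractions on $L_p$, $1<p<\infty$, the following are equivalent:
{\rm(a)} the semigroup is bounded analytic;
{\rm(b)} $A$ has a bounded $H^\infty$ calculus on $\Sigma_\theta$ for some $\theta<\pi/2$;
{\rm(c)} $A$ has maximal regularity.
\end{cl}

\begin{proof}
Theorem~\ref{main} shows that (a) implies (b). Assume (b). By reflexivity, $L_p=\ker A\oplus\overline{{\rm ran}\,A}$, and (c) is trivial on the first summand. On the second, the calculus extends to $H^\infty(\Sigma_\theta)$ \cite[Chapter 5]{Haase}, so that
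\begin{equation}\label{bip}
\|A^{i\xi}\|\le Ce^{\theta|\xi|}\qquad(\xi\in\R)\ .
\end{equation}
The space $L_p$ is UMD \cite{PX}. On a UMD space, \eqref{bip} with $\theta<\pi/2$ implies maximal regularity \cite{DV,PS}. Finally, (c) implies (a) on every Banach space \cite{Dore}.
\end{proof}

Our second theorem extends Theorem~\ref{LMX}. Recall that $x_n\to x$ {\em bilaterally almost uniformly} if for each $\varepsilon>0$ there is a projection $e$ with $\tau(1-e)<\varepsilon$ and $\|e(x_n-x)e\|_\infty\to0$.

\begin{thm}\label{max}
Let $1<p<\infty$.

\noindent{\rm(i)} Let $e^{-tA}$ be a bounded analytic semigroup of positive contractions on $L_p$. For each $x\in L_p^+$ there is $a\in L_p^+$ with $\|a\|_p\le C\|x\|_p$ and $e^{-tA}x\le a$ for all $t>0$.

\noindent{\rm(ii)} Let $T$ be a positive analytic contraction on $L_p$. For each $x\in L_p^+$ there is $a\in L_p^+$ with $\|a\|_p\le C\|x\|_p$ and $T^nx\le a$ for all $n\geq1$. For each $x\in L_p$, the sequence $T^nx$ converges bilaterally almost uniformly.

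\noindent{\rm(iii)} With $T$ as in {\rm(ii)}, $\|Q(T)\|\le C\max_{|\zeta|\le1}|Q(\zeta)|$ for every polynomial $Q$.

The constants do not depend on $x$ or $Q$.
\end{thm}

\begin{remark}
No Schwarz inequality or $2$-positivity is assumed. Since $\theta$ and $C$ in Theorem~\ref{main} are independent of $\M$, the theorem is a dimension-free inequality already for $\M=M_n(\C)$. We do not determine the best angle, and we do not treat algebras of type III.
\end{remark}

In Section 2 we embed a positive contraction of $L_p$ in an analytic family of contractions on the whole scale $L_r$. Section 3 bounds the functional calculus at $r=2$ and at even $r$. Section 4 proves Theorem~\ref{main}, and Section 5 proves Theorem~\ref{max}.

\section{Duality, weights and monotonicity}

We use three standard facts about $L_p$, $1<p<\infty$; see \cite{PX}.
\begin{itemize}
\item If $0\le x\le v$ and $v$ is nonsingular, then $x=v^{1/2}cv^{1/2}$ for a unique $c\in\M$, and $0\le c\le1$.
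\item For $x,y\ge0$ one has $\|x\|_p^p+\|y\|_p^p\le\|x+y\|_p^p$. Hence bounded increasing nets in $L_p^+$ converge in norm.
\item The derivative of $\frac1p\|\cdot\|_p^p$ at $u\ge0$ in a self-adjoint direction $h$ is $\tau(u^{p-1}h)$.
\end{itemize}

The first lemma is a noncommutative converse to Schur's test. The commutative case is due to Gagliardo \cite{Gag}; see also \cite{Weis82}. There one iterates an order preserving map built from the powers $p-1$ and $q-1$. For $p\ne2$ one of these powers is not operator monotone, so we argue instead with the dual expression for the norm.

\begin{lm}\label{weights}
Let $T$ be a positive map on $L_p$ with $\|T\|<1$, and let $u_0\in L_p^+$, $w_0\in L_q^+$. There are $u\ge u_0$ in $L_p$ and $w\ge w_0$ in $L_q$ such that
\begin{equation}\label{schur}
T(u)\le w^{q-1}\qquad\text{and}\qquad T^\dagger(w)\le u^{p-1}\ .
\end{equation}
\end{lm}

\begin{proof}
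On $L_p^+\times L_q^+$ define
\[
\Psi(u,w)=\tau(T(u)w)-\tfrac1p\|u\|_p^p-\tfrac1q\|w\|_q^q\ .
\]
By the inequalities of H\"older and Young,
\begin{equation}\label{coerc}
\Psi(u,w)\le-(1-\|T\|)\left(\tfrac1p\|u\|_p^p+\tfrac1q\|w\|_q^q\right)\ .
\end{equation}
Write $(u,w)\preceq(u',w')$ if $u\le u'$, $w\le w'$ and $\Psi(u,w)\le\Psi(u',w')$. By \eqref{coerc}, the set of pairs above $(u_0,w_0)$ is bounded in norm. A chain in this set is thus a bounded increasing net. It converges in norm, and its limit is an upper bound because $\Psi$ is continuous. Zorn's Lemma gives a maximal pair $(u,w)$.

By maximality, $\Psi(u+th,w)\le\Psi(u,w)$ for all $h\in L_p^+$ and $t>0$. Differentiating at $t=0$ gives $\tau(hT^\dagger(w))\le\tau(hu^{p-1})$. Since $h\ge0$ is arbitrary, this is the second inequality in \eqref{schur}. Varying $w$ gives the first.
\end{proof}

Let $S=\{z\in\C:0<\re z<1\}$. Call $x\in\M$ {\em simple} if $|x|$ is a finite linear combination of projections of finite trace. Simple elements are dense in $L_r$ for $r<\infty$.

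\begin{defi}\label{test}
Let $z_1\in S$ and $s=\re z_1$. Let $x=U|x|$ and $y=V|y|$ be simple, with $\|x\|_{1/s}=\|y\|_{1/(1-s)}=1$. The functions
\[
x(z)=U|x|^{1+(z-z_1)/s}\ ,\qquad y(z)=V|y|^{1-(z-z_1)/(1-s)}
\]
form a {\em test pair at $z_1$}. The powers are taken on the supports.
\end{defi}

These functions are entire, with values in $L_1\cap\M$. On $\overline S$ they satisfy
\[
\|x(z)\|_{1/\re z}=\|y(z)\|_{1/(1-\re z)}=1\ .
\]
By duality, the norm of an operator $G$ on $L_{1/s}$ is the supremum of $|\tau(G(x(z_1))\,y(z_1))|$ over all test pairs at $z_1$.

\begin{thm}\label{family}
Suppose that $L_p^+$ contains a nonsingular element. Let $T$ be a positive map on $L_p$ with $\|T\|<1$. There are $\rho<1$ and operators $T_z$ on $L_{1/\re z}$, $z\in S$, such that:

\noindent{\rm(a)} $T_{1/p}=T$, and $\|T_z\|\le\rho$ for all $z\in S$;

\noindent{\rm(b)} for every $g$ analytic on the open unit disc and every test pair, the function $z\mapsto\tau\big(g(T_z)(x(z))\,y(z)\big)$ is bounded and analytic on $S$.
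\end{thm}

For completely positive maps, a closely related statement is Pisier's description of regular operators by complex interpolation \cite{Pis}. The bound in (a) is the monotonicity of sandwiched norms under positive maps \cite{HJX,Beigi,MHR}, whose proof we repeat in the form needed here. The operators $T_z$ need not be positive when $z$ is not real.

\begin{proof}
Fix $\rho$ with $\|T\|<\rho<1$. Apply Lemma~\ref{weights} to $T/\rho$ with nonsingular $u_0$ and $w_0$. Then $u$ and $w$ are nonsingular. Put $v=w^{q-1}$, $a=u^p$ and $b=v^p=vw$. By \eqref{schur}, the formulas
\begin{align*}
\rho^{-1}T(u^{1/2}cu^{1/2})&=v^{1/2}\Lambda(c)v^{1/2}\ ,\\
\rho^{-1}T^\dagger(w^{1/2}cw^{1/2})&=u^{(p-1)/2}\Lambda'(c)u^{(p-1)/2}
\end{align*}
define positive linear maps $\Lambda,\Lambda'$ on $\M$ with $\Lambda(1)\le1$ and $\Lambda'(1)\le1$. They are contractions by the Russo--Dye Theorem. For $c,c'\in\M$,
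\[
\tau\big(b^{1/2}\Lambda(c)b^{1/2}c'\big)=\rho^{-1}\tau\big(T(u^{1/2}cu^{1/2})\,w^{1/2}c'w^{1/2}\big)=\tau\big(a^{1/2}ca^{1/2}\Lambda'(c')\big)\ .
\]
Taking the supremum over $\|c'\|_\infty\le1$, we find
\begin{equation}\label{L1}
\|b^{1/2}\Lambda(c)b^{1/2}\|_1\le\|a^{1/2}ca^{1/2}\|_1\ .
\end{equation}

Let $e_n$ and $f_n$ be the spectral projections of $a$ and $b$ for the interval $[1/n,n]$. They have finite trace and increase to $1$. For $x\in\bigcup_ne_n\M e_n$ and $z\in\overline S$, define
\begin{equation}\label{Tz}
T_z(x)=\rho\,b^{z/2}\Lambda(a^{-z/2}xa^{-z/2})b^{z/2}\in L_{1/\re z}\ .
\end{equation}
Then $T_{1/p}(x)=T(x)$. Imaginary powers of $a$ and $b$ are unitary. Hence $\|T_z(x)\|_\infty\le\rho\|x\|_\infty$ when $\re z=0$, and by \eqref{L1}, $\|T_z(x)\|_1\le\rho\|x\|_1$ when $\re z=1$.

Take a test pair at $z_1\in S$ with $x\in e_n\M e_n$ and $y\in f_n\M f_n$. The function $\tau(T_z(x(z))\,y(z))$ is entire and bounded on $\overline S$, and its modulus is at most $\rho$ on both boundary lines. By the three-lines lemma the same bound holds at $z_1$. By density, $T_{z_1}$ extends to $L_{1/\re z_1}$ with norm at most $\rho$. This proves (a).

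For (b), put $T_{z,n}(x)=f_nT_z(e_nxe_n)f_n$. By \eqref{Tz}, $T_{z,n}$ is an entire function of $z$ with values in the bounded operators on $\M$. For any test pair and $k\ge0$, the function $\tau(T_{z,n}^k(x(z))\,y(z))$ is therefore entire. On $S$ it is bounded by $\rho^k$. For fixed $z\in S$, $T_{z,n}\to T_z$ strongly on $L_{1/\re z}$. By Vitali's Theorem, $\tau(T_z^k(x(z))\,y(z))$ is analytic on $S$, and it is bounded by $\rho^k$. Summing the Taylor series of $g$ gives (b).
\end{proof}

\section{The functional calculus on $L_2$ and for even exponents}

In this section $A=1-T$, where $\|T\|<1$ and $T$ need not be positive. Then $e^{-tA}=e^{-t}e^{tT}$ is a contraction semigroup. The spectrum of $A$ is a compact subset of the open right half plane, and $f(A)$ is given by the Riesz--Dunford calculus.

\subsection{Two results on the angle}

By a Neumann series, any generator satisfying \eqref{an} is sectorial of some angle $\omega_K<\pi/2$, and both $\omega_K$ and the resolvent bounds depend only on $K$. We quote two theorems.

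\begin{thm}[von Neumann; McIntosh \cite{Mc}]\label{hilb}
On a Hilbert space, $\|f(A)\|\le\|f\|_{\pi/2}$ for $f\in H^\infty(\Sigma_{\pi/2})$. If $A$ also satisfies \eqref{an}, there are $\theta_2\in(\omega_K,\pi/2)$ and $C_2\ge1$, depending only on $K$, such that $\|f(A)\|\le C_2\|f\|_{\theta_2}$ for $f\in H^\infty(\Sigma_{\theta_2})$.
\end{thm}

\begin{thm}[Cowling, Doust, McIntosh and Yagi {\cite[Theorem 5.4]{CDMY}}]\label{cdmy}
On a Banach space, suppose that $A$ satisfies \eqref{an}, and that for some $\theta_1\in(\pi/2,\pi)$ and $\omega<\pi/2$,
\[
\|f(A)\|\le C'\|f\|_{\theta_1}\quad(f\in H^\infty(\Sigma_{\theta_1}))\ ,\qquad\|A^{i\xi}\|\le C'e^{\omega|\xi|}\quad(\xi\in\R)\ .
\]
Then for $\max(\omega,\omega_K)<\theta<\pi/2$ we have $\|f(A)\|\le C\|f\|_\theta$ for $f\in H^\infty(\Sigma_\theta)$, where $C$ depends only on $K,C',\theta_1,\omega,\theta$.
\end{thm}

The cited results apply to injective sectorial operators with dense domain and range. The stated uniformity of the constants follows by applying them to an $\ell_2$ direct sum of operators with the same data.

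\subsection{Even exponents}

When $r$ is even, $\|x\|_r^r$ is a polynomial. In that case the monotonicity of the norm along the semigroup is enough to bound the calculus on wide sectors.

\begin{lm}\label{even}
Let $r$ be an even integer and $\pi/2<\theta<\pi$. There is $C(r,\theta)\geq1$ such that, for every $T$ on $L_r$ with $\|T\|<1$ and every $f\in H^\infty(\Sigma_\theta)$,
\[
\|f(A)\|\le C(r,\theta)\|f\|_\theta\ .
\]
\end{lm}

\begin{proof}
Put $F(w)=\tau((w^*w)^{r/2})$, and let $D(w;h)$ be the derivative of $F$ at $w$ in the direction $h$. It is real linear in $h$, and a real polynomial of degree $r-1$ in $w$. Since $F$ is convex and $e^{-tA}$ is a contraction,
\begin{equation}\label{acc}
D\big(w;(1-e^{-tA})w\big)\ge F(w)-F(e^{-tA}w)\ge0\ .
\end{equation}

Call $h\in H^\infty(\Sigma_\theta)$ {\em real} if it is real on $(0,\infty)$. Fix $\theta'\in(\pi/2,\theta)$, and let $\Gamma$ be the boundary of $\Sigma_{\theta'}$, oriented upwards. For real $h$ and $t>0$ put
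\[
\nu_h(t)=-\frac1{2\pi i}\int_\Gamma e^{t\mu}\mu^{1/2}h(\mu)\,d\mu\ .
\]
This is a real number, and $|\nu_h(t)|\le C_\theta\|h\|_\theta\,t^{-3/2}$. For $\re\lambda>0$, the theorems of Fubini and Cauchy give
\[
\int_0^\infty(1-e^{-t\lambda})\nu_h(t)\,dt=-\frac1{2\pi i}\int_\Gamma\frac{\lambda\,\mu^{1/2}h(\mu)}{\mu(\mu-\lambda)}\,d\mu=\lambda^{1/2}h(\lambda)\ .
\]
The convergence is locally uniform, so we may substitute $A$ for $\lambda$. Let $B=A^{1/2}$, so that $B=(2\sqrt\pi)^{-1}\int_0^\infty(1-e^{-tA})t^{-3/2}dt$. Comparing the two integrals by means of \eqref{acc}, we find $c=c(\theta)\ge1$ such that
\begin{equation}\label{local}
|D(w;Bh(A)w)|\le c\,\|h\|_\theta\,D(w;Bw)
\end{equation}
for all $w\in L_r$ and all real $h$. Also, $e^{-sB}\to0$ in norm as $s\to\infty$, and hence
\begin{equation}\label{flow}
F(w)=\int_0^\infty D(e^{-sB}w;Be^{-sB}w)\,ds\ .
\end{equation}

Now let $f$ be real with $\|f\|_\theta\le1$. Let $x\in L_r$ and $y=f(A)x$, and put $x_s=e^{-sB}x$ and $y_s=e^{-sB}y$. Consider
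\[
P_s(\sigma)=D(\sigma x_s+y_s;By_s)\ ,
\]
which is a polynomial of degree less than $r$ in $\sigma\in\R$. For $\sigma\ge2$, the function $h=f/(\sigma+f)$ is real, $\|h\|_\theta\le2/\sigma$, and $h(A)(\sigma x_s+y_s)=y_s$. By \eqref{local} and \eqref{flow},
\begin{equation}\label{gain}
\int_0^\infty|P_s(\sigma)|\,ds\le\frac{2c}\sigma F(\sigma x+y)\ .
\end{equation}
The $r$-th finite difference of $P_s$ vanishes. Thus $|P_s(0)|\le\sum_{j=1}^r\binom rj|P_s(jN)|$ for any $N\geq2$. Apply \eqref{flow} to $y$ and then use \eqref{gain}:
\[
\|y\|_r^r=\int_0^\infty P_s(0)\,ds\le\frac{2^{r+1}c}N\big(rN\|x\|_r+\|y\|_r\big)^r\le\frac{2^{2r}c}N\big((rN)^r\|x\|_r^r+\|y\|_r^r\big)\ .
\]
With $N=2^{2r+1}c$, this gives $\|y\|_r\le rN\|x\|_r$. A general $f$ is $f_1+if_2$, with $f_1,f_2$ real and $\|f_j\|_\theta\le\|f\|_\theta$. So $C(r,\theta)=2rN$ will do.
\end{proof}

\section{Interpolation proof of Theorem~\ref{main}}

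The hypothesis \eqref{an} concerns the single member $T_{1/p}$ of the family in Theorem~\ref{family}. The three-lines lemma cannot use information at one point, but the Schwarz Lemma can. This device goes back to \v Sne\u\i berg's stability theorem \cite{Sn}; see also Fackler \cite{Fa} for the extrapolation of analyticity. Let
\[
I=\{\tfrac12+is:|s|\le1\}\ ,\qquad A_z=1-T_z\ .
\]

\begin{lm}\label{harnack}
Let $T$ be as in Theorem~\ref{family}, and suppose that $A=1-T$ satisfies \eqref{an}. Then for $z\in I$, the operator $A_z$ on $L_2$ satisfies \eqref{an} with a constant $K'$ depending only on $p$ and $K$.
\end{lm}

\begin{proof}
Fix $\lambda$ with $\re\lambda>0$. Put $t=|\lambda|/(2K)$ and $\Phi_z=t(t+\lambda+A_z)^{-1}$. Since $T_z$ is a contraction, $\|\Phi_z\|\le t/(|1+t+\lambda|-1)\le1$ for all $z\in S$. By \eqref{an},
\[
\|\Phi_{1/p}\|\le\frac{tK}{|t+\lambda|}\le\frac12\ .
\]
Take a test pair at $z_1\in I$, and put $\varphi(z)=\tau(\Phi_z(x(z))\,y(z))$. By Theorem~\ref{family}, $\varphi$ is analytic on $S$. We have $|\varphi|\le1$ and $|\varphi(1/p)|\le1/2$.

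Let $d<1$ be the largest pseudo-hyperbolic distance in $S$ from $1/p$ to a point of $I$. It depends only on $p$. The Schwarz--Pick Lemma gives
\[
|\varphi(z_1)|\le\kappa:=\frac{1/2+d}{1+d/2}<1\ .
\]
Taking the supremum over test pairs, $\|\Phi_{z_1}\|\le\kappa$. Finally, $\lambda+A_{z_1}=(t+\lambda+A_{z_1})(1-\Phi_{z_1})$, and so
\[
\|(\lambda+A_{z_1})^{-1}\|\le\frac1{t(1-\kappa)}=\frac{2K}{(1-\kappa)|\lambda|}\ .\qedhere
\]
\end{proof}

\begin{lm}\label{bounded}
Let $1<p<\infty$ and $K\ge1$. There are $\theta\in(\omega_K,\pi/2)$ and $C$, depending only on $p$ and $K$, with the following property. If $T$ is a positive map on $L_p$, $\|T\|<1$, and $A=1-T$ satisfies \eqref{an}, then $\|f(A)\|\le C\|f\|_\theta$ for all $f\in H^\infty(\Sigma_\theta)$.
\end{lm}

\begin{proof}
For $p=2$ this is Theorem~\ref{hilb}. The hypotheses pass to $T^\dagger$, and $f(A)^\dagger=f(A^\dagger)$. We may therefore assume that $p>2$.

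We may also assume that $L_p^+$ contains a nonsingular element. Indeed, given $x\in L_p$, let $u_0=\sum_{k\ge0}T^k(|x|+|x^*|)$, and let $e$ be its support. Since $T(u_0)\le u_0$, the map $T$ preserves $u_0^{1/2}\M u_0^{1/2}$. It then preserves the closure $eL_pe=L_p(e\M e)$, which contains $x$. The restriction of $T$ satisfies the same hypotheses, and it suffices to bound $f(A)$ there.

Let $T_z$ be the family of Theorem~\ref{family}, and let $r$ be the smallest even integer exceeding $p$. The point $1/p$ lies in the strip
\[
S'=\{z:1/r<\re z<1/2\}\ .
\]
Let $m\in(0,1)$ be the harmonic measure of $I$ in $S'$, seen from $1/p$. Let $\theta_2<\pi/2$ and $C_2$ be given by Theorem~\ref{hilb} for the constant $K'$ of Lemma~\ref{harnack}. Choose $\theta_1\in(\pi/2,\pi)$ so close to $\pi/2$ that
\begin{equation}\label{omega}
\omega:=(1-m)\theta_1+m\theta_2<\frac\pi2\ ,
\end{equation}
and put $C_1=C(r,\theta_1)$. All these numbers depend only on $p$ and $K$.

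Let $f\in H^\infty(\Sigma_{\theta_1})$, take a test pair at $1/p$, and put
\[
\varphi(z)=\tau\big(f(A_z)(x(z))\,y(z)\big)\ .
\]
By Theorem~\ref{family} with $g(\zeta)=f(1-\zeta)$, this function is bounded and analytic on $S$. On both boundary lines of $S'$ we have $|\varphi|\le C_1\|f\|_{\theta_1}$, by Lemma~\ref{even} on $\re z=1/r$ and by Theorem~\ref{hilb} on $\re z=1/2$. On $I$, Lemma~\ref{harnack} and Theorem~\ref{hilb} give the further bound $|\varphi|\le C_2\|f\|_{\theta_2}$.

Since $\log|\varphi|$ is subharmonic and bounded above, its value at $1/p$ is at most its integral against harmonic measure. Taking the supremum over test pairs, we obtain
\begin{equation}\label{twoconst}
\|f(A)\|\le\big(C_1\|f\|_{\theta_1}\big)^{1-m}\big(C_2\|f\|_{\theta_2}\big)^m\ .
\end{equation}
Put $C'=C_1^{1-m}C_2^m$. As $\|f\|_{\theta_2}\le\|f\|_{\theta_1}$, \eqref{twoconst} gives $\|f(A)\|\le C'\|f\|_{\theta_1}$. For $f(\lambda)=\lambda^{i\xi}$ it gives $\|A^{i\xi}\|\le C'e^{\omega|\xi|}$. In view of \eqref{omega}, Theorem~\ref{cdmy} completes the proof.
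\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For $\varepsilon>0$, the resolvent $R_\varepsilon=(1+\varepsilon A)^{-1}$ is a positive contraction. Let $Y_\varepsilon=AR_\varepsilon$. For $\re\lambda>0$, the number $\mu=\lambda/(1+\varepsilon\lambda)$ has positive real part, and
\begin{equation}\label{yos}
\lambda(\lambda+Y_\varepsilon)^{-1}=\frac{\varepsilon\lambda}{1+\varepsilon\lambda}+\frac1{1+\varepsilon\lambda}\,\mu(\mu+A)^{-1}\ .
\end{equation}
Thus $Y_\varepsilon$ satisfies \eqref{an} with constant $K+1$. So does
\[
A_\varepsilon:=Y_\varepsilon+\varepsilon=\frac{1+\varepsilon^2}\varepsilon\left(1-\frac{R_\varepsilon}{1+\varepsilon^2}\right)\ .
\]
Both \eqref{an} and the conclusion of Lemma~\ref{bounded} are unchanged when $A$ is multiplied by a positive number. That lemma, applied to $T=R_\varepsilon/(1+\varepsilon^2)$, therefore gives $\|f(A_\varepsilon)\|\le C\|f\|_\theta$, with $\theta\in(\omega_{K+1},\pi/2)$ and $C$ independent of $\varepsilon$.

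By \eqref{yos}, $(\lambda+A_\varepsilon)^{-1}\to(\lambda+A)^{-1}$ in norm for $\re\lambda>0$ as $\varepsilon\to0$. The operators $A_\varepsilon$ are uniformly sectorial of angle $\omega_{K+1}$. By Vitali's Theorem, their resolvents converge at every point outside $\overline{\Sigma_{\omega_{K+1}}}$. For $f\in H_0^\infty(\Sigma_\theta)$, dominated convergence in the Cauchy integral gives $f(A_\varepsilon)\to f(A)$, and \eqref{maineq} follows.
\end{proof}

\section{Proof of Theorem~\ref{max}}

We combine Theorem~\ref{main} with the Mellin transform argument of Cowling \cite{Cow} and with the following recent theorem, which was not used above.

\begin{thm}[Noncommutative Akcoglu Theorem \cite{NCA}]\label{akc}
Let $1<p<\infty$, let $T$ be a positive contraction on $L_p$, and let $x\in L_p^+$. There is $a\in L_p^+$ with $\|a\|_p\le C_p\|x\|_p$ and $\frac1n\sum_{k=0}^{n-1}T^kx\le a$ for all $n\ge1$.
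\end{thm}

\begin{proof}[Proof of Theorem~\ref{max}{\rm(i)}]
We first bound the resolvents. For $t\ge\varepsilon$ and $c=\varepsilon/t$,
\[
(1+tA)^{-1}x=\sum_{k\ge0}c(1-c)^kR_\varepsilon^k(R_\varepsilon x)\ .
\]
The coefficients decrease and sum to $1$, so this is a convex combination of Ces\`aro means of $R_\varepsilon$ applied to $R_\varepsilon x$. Theorem~\ref{akc} gives a majorant of norm at most $C_p\|x\|_p$ that serves for all $t\ge\varepsilon$. Let $a_1$ be a weak cluster point of these majorants as $\varepsilon\to0$. Then $(1+tA)^{-1}x\le a_1$ for all $t>0$, and $\|a_1\|_p\le C_p\|x\|_p$.

Next let $\phi(\lambda)=e^{-\lambda}-(1+\lambda)^{-1}$. With $\theta$ as in Theorem~\ref{main}, fix $\theta'\in(\theta,\pi/2)$. The function $\phi$ lies in $H_0^\infty$ of every sector of angle less than $\pi/2$. By Mellin inversion and a rotation of the contour,
\[
\phi(\lambda)=\int_\R M(\xi)\lambda^{i\xi}\,d\xi\quad(\lambda\in\Sigma_\theta)\ ,\qquad|M(\xi)|\le Ce^{-\theta'|\xi|}\ .
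\]
Let $x'$ be the component of $x$ in $\overline{{\rm ran}\,A}$, so that $\|x'\|_p\le2\|x\|_p$, and put $y_\xi=A^{i\xi}x'$. Since $\phi(tA)$ vanishes on $\ker A$, \eqref{bip} gives
\[
\phi(tA)x=\int_\R M(\xi)t^{i\xi}y_\xi\,d\xi\ .
\]
The left side is self-adjoint, and $\re(\zeta y)\le|\zeta|(|\re y|+|\im y|)$ for $\zeta\in\C$ and $y\in L_p$. Hence, for all $t>0$,
\[
\phi(tA)x\le a_2:=\int_\R|M(\xi)|\big(|\re y_\xi|+|\im y_\xi|\big)\,d\xi\ .
\]
By \eqref{bip} and $\theta'>\theta$, we have $\|a_2\|_p\le C\|x\|_p$. Take $a=a_1+a_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{max}{\rm(ii)} and {\rm(iii)}]
Put $A=1-T$, so that $\|AT^k\|\le C/(k+1)$. The semigroup $e^{-tA}=e^{-t}e^{tT}$ consists of positive contractions. Summing the exponential series gives $\|tAe^{-tA}\|\le C$, so the semigroup is bounded analytic.

By Theorem~\ref{main}, $A$ has a bounded $H^\infty$ calculus of angle less than $\pi/2$. For an analytic contraction, this is equivalent to a bound $\|Q(T)\|\le C\sup_\Omega|Q|$ for all polynomials $Q$, where $\Omega$ is a Stolz domain in the unit disc \cite[Proposition 4.1]{LM}. This proves (iii).

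Let $E=e^{-A}$. Then $E-T=A^2\int_0^1(1-s)e^{-sA}ds$, and $\|A^2T^kE^l\|\le C/(k+l+1)^2$. Therefore
\[
\|E^n-T^n\|\le\sum_{k=0}^{n-1}\|T^kE^{n-1-k}(E-T)\|\le\frac Cn\ .
\]
For self-adjoint $z_n\in L_p$, operator monotonicity of the $p$-th root gives
\begin{equation}\label{lp}
\pm z_n\le\Big(\sum_j|z_j|^p\Big)^{1/p}\ ,
\end{equation}
and the right side has norm $(\sum_j\|z_j\|_p^p)^{1/p}$. For $x\ge0$, apply this to $z_n=(T^n-E^n)x$, and use (i) to bound $E^nx$. This proves the maximal inequality in (ii).

For the convergence we may assume that $x$ is self-adjoint. Let $P$ be the projection onto $\ker A$ along $\overline{{\rm ran}\,A}$. We can write $x=Px+Ay+x'$, with $y$ and $x'$ self-adjoint and $\|x'\|_p$ as small as we like. Bound $\pm T^nx'\le T^n|x'|$ by the maximal inequality. Bound the tail of the sequence $T^nAy$ by \eqref{lp}, using $\|T^nAy\|_p\le C\|y\|_p/n$. For each $k$ we obtain $N_k$ and $c_k\in L_p^+$ with
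\[
\|c_k\|_p\le4^{-k}\ ,\qquad\pm(T^nx-Px)\le c_k\quad\text{for }n\ge N_k\ .
\]
Let $e$ be the infimum over $k\ge k_0$ of the spectral projections of $c_k$ for $[0,2^{-k}]$. By Chebyshev's inequality, $\tau(1-e)\le\sum_{k\ge k_0}2^{-kp}$, which is small for large $k_0$. Moreover $\|e(T^nx-Px)e\|_\infty\le2^{-k}$ for $k\geq k_0$ and $n\ge N_k$. Thus $T^nx\to Px$ bilaterally almost uniformly.
\end{proof}

\end{document}
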